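\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\gh}{\mathcal{G}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inf}{Inf}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Subcritical sharpness for level sets of gradient fields\\ on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\varphi$ be the Gaussian free field on a transient vertex-transitive graph or, more generally, an invariant gradient field with a uniformly convex potential. Let $K_o^h$ be the cluster of a fixed vertex in $\{\varphi\ge h\}$, and let $h_*$ be the critical level. We prove that $h_*<\infty$ and that for every $h>h_*$,
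\[
 \p\big(|K_o^h|\ge n\big)=O\big(e^{-(\log n)^k}\big)\qquad\text{for every $k\geq 1$.}
\]
The decay is stretched-exponential if the graph has polynomial growth, if it is nonamenable, or if $\varphi$ is the Gaussian free field. In particular, the phase transition of the Ginzburg--Landau $\nabla\varphi$ model on $\Z^d$, $d\ge3$, is sharp on the subcritical side. Our main lemma takes the form of Easo's approximately monotone coupling \cite{Easo}: outside an error event, conditioning a cluster to be small does no more harm than slightly raising the level.
\end{abstract}

\section{Introduction}

Given a random real function $\varphi$ on the vertices of a graph, declare a vertex $x$ to be open when $\varphi_x\ge h$. This model is called \emph{level-set percolation}. Bricmont, Lebowitz and Maes \cite{BLM} studied it for massless fields, whose correlations are not summable. A basic question is whether its phase transition is \emph{sharp}: once $h$ is large enough that all clusters are finite, must they already be very small? For the Gaussian free field on $\Z^d$, Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} proved that they must. In this paper we answer the question for all uniformly convex gradient fields on all transient transitive graphs.

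Throughout, $G=(V,E)$ is an infinite, connected, locally finite, vertex-transitive graph on which simple random walk is transient. We write $D$ for its degree, $o$ for a fixed vertex, $B(x,r)$ for a ball, and $v(r):=|B(o,r)|$. We also fix $\Lambda\ge1$. Unless we say otherwise, $c,C\in(0,\infty)$ are constants that depend only on $G$, $\Lambda$ and any subscripts, and may change from line to line.

\begin{defn}\label{def:field}
A \emph{finite-volume gradient measure} on a finite set $W\subset V$ is a probability measure on $\R^W$ with density proportional to $e^{-H}$, where
\[
 H(\varphi)=\sum_{xy}U_{xy}(\varphi_x-\varphi_y)+\frac\kappa2\sum_{x\in W}\varphi_x^2 .
\]
Here the first sum is over the edges meeting $W$, each with a fixed orientation, $\varphi:=0$ off $W$, $\kappa\in[0,1]$, and each $U_{xy}\in C^2(\R)$ satisfies $1\le U_{xy}''\le\Lambda$. A \emph{gradient field} is a random element of $\R^V$ whose law is invariant under a transitive group of automorphisms and is a weak limit of finite-volume gradient measures on sets $W_n\uparrow V$. The potentials and $\kappa$ may depend on $n$.
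\end{defn}

The choice $U_{xy}(t)=t^2/2$, $\kappa=0$ gives the \emph{Gaussian free field}. Boundary conditions can be absorbed into the potentials, so every invariant extremal Gibbs measure for such potentials is a gradient field. So is the usual massless \emph{Ginzburg--Landau $\nabla\varphi$ field} with an even uniformly convex potential, after rescaling $\varphi$. This field is obtained by letting $W\uparrow V$ with $\kappa>0$ fixed and then taking a subsequential limit as $\kappa\downarrow0$. (Tightness follows from transience and the Brascamp--Lieb inequality. See \cite{Funaki} for background.)

Let $\omega^h:=(\1_{\varphi_x\ge h})_{x\in V}$, and let $K^h_x$ be the open cluster of $x$ in $\omega^h$, which is empty if $x$ is closed. Define
\[
 \theta(h):=\p(|K_o^h|=\infty),\qquad h_*:=\inf\{h:\theta(h)=0\}.
\]

\begin{thm}\label{thm:main}
Every gradient field on $G$ has $h_*<\infty$, and for all $h>h_*$ and $k\ge1$,
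\[
 \p(|K_o^h|\ge n)=O\big(e^{-(\log n)^k}\big)\quad\text{as }n\to\infty.
\]
In particular, $\e|K_o^h|<\infty$. Suppose in addition that
\begin{equation}\label{cases}
 \text{$G$ has polynomial growth, or $G$ is nonamenable, or $\varphi$ is the Gaussian free field.}
\end{equation}
Then for every $h>h_*$ there is $a>0$ such that $\p(|K_o^h|\ge n)=O(e^{-n^a})$.
\end{thm}

On $\Z^d$, sharpness is often expressed in terms of a second critical level $h_{**}$. This is the infimum of the levels at which the probability of an open path from $B(o,r)$ to the complement of $B(o,2r)$ has limit inferior zero. Theorem~\ref{thm:main} and a union bound give
\[
 h_*=h_{**}\qquad\text{for every gradient field on $\Z^d$, $d\ge3$.}
\]

For the Gaussian free field on $\Z^d$, Rodriguez and Sznitman \cite{RS} proved that $h_{**}$ is finite and that connection probabilities decay rapidly above it. The equality $h_*=h_{**}$ was established in \cite{DGRS}. Muirhead \cite{Muirhead} gave a second proof, which covers many other strongly correlated Gaussian fields in Euclidean space. Both proofs use a decomposition into independent finite-range Gaussian fields, together with polynomial volume growth. Sharpness for the Gaussian free field is also known on regular trees \cite{AC}. For non-Gaussian gradient fields on $\Z^d$, Rodriguez \cite{Rod} proved decoupling inequalities and deduced rapid decay above a finite auxiliary level. Recent sharpness theorems for dependent models concern short-range dependence \cite{HM} or random cluster representations of spin systems \cite{PV}.

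To our knowledge, Theorem~\ref{thm:main} is new in two directions. It is the first such result for massless non-Gaussian gradient fields, even on $\Z^d$. It is also the first for the Gaussian free field on general transitive graphs. The proof gives in addition a lower bound on the density of infinite clusters, with constants that do not depend on the field.

\begin{cor}\label{cor:lower}
For every gradient field on $G$, every $k\geq1$ and every real $h\in[h_*-1,h_*)$,
\[
 \theta(h)\ge\exp\big(-C_k(h_*-h)^{-1/k}\big).
\]
Under \eqref{cases}, we have $\theta(h)\ge c(h_*-h)^C$.
\end{cor}

Exponential decay is false in general: for the Gaussian free field on $\Z^d$, the correct value of $a$ is $(d-2)/d$, up to a constant factor in the exponent \cite{PS}. We do not obtain optimal exponents, and outside the cases \eqref{cases} we do not obtain stretched-exponential decay. We also do not address local uniqueness below $h_*$, which is the other half of \cite{DGRS}.

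\subsection{Gradient fields and the Langevin dynamics}\label{sec:background}

We collect the standard facts that we will use.

\paragraph{Geometry.} By theorems of Gromov and Trofimov, either $v(r)\asymp r^d$ for some integer $d$, or $v(r)\ge c_dr^d$ for every $d$. In the first case, transience forces $d\ge3$. Write $\mathcal D(u):=\sum_{xy\in E}(u(x)-u(y))^2$. Whenever $v(r)\ge c_dr^d$, every finitely supported $u$ satisfies the Nash inequality
\begin{equation}\label{nash}
 \norm{u}_2^{2+4/d}\le C_d\,\mathcal D(u)\norm{u}_1^{4/d}.
\end{equation}
If $G$ is nonamenable, then $\norm u_2^2\le C\mathcal D(u)$. See \cite[Sections 5, 10 and 14]{Woess}.

\paragraph{Dynamics.} Fix a finite-volume gradient measure on $W$. Let $(B_t(y))_{t\in\R}$, for $y\in W$, be independent two-sided Brownian motions. Since $H$ is strongly convex with bounded Hessian, the equation
\begin{equation}\label{sde}
 d\Phi_t=-\nabla H(\Phi_t)\,dt+\sqrt2\,dB_t
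\end{equation}
has a unique stationary solution. Each $\Phi_t$ is a function of the increments of $B$ before time $t$, and $\varphi:=\Phi_0$ has the given law. The Hessian $L_t:=\nabla^2H(\Phi_t)$ acts on functions vanishing off $W$ by
\[
 L_tu(x)=\kappa u(x)+\sum_{y\sim x}a_t(xy)\big(u(x)-u(y)\big),\qquad a_t(xy)\in[1,\Lambda].
\]

Call $f:\R^W\to\R$ a \emph{test function} if it is smooth, bounded, nondecreasing in each coordinate, and has bounded gradient. The variable $f(\varphi)$ is a Lipschitz function of $B$ in Cameron--Martin directions. Linearising \eqref{sde} shows that its derivative with respect to the noise $dB_{-t}(y)$ is $\sqrt2\,u_t(y)$, where
\begin{equation}\label{heat}
 \partial_tu_t=-L_{-t}u_t\quad(t\geq0),\qquad u_0=\nabla f(\varphi).
\end{equation}
This is the Helffer--Sj\"ostrand representation in its dynamical form; see \cite{Funaki}.

Equation \eqref{heat} is a heat equation with killing. Hence $u_t\ge0$ and $\norm{u_t}_1\le\norm{u_0}_1$, and moreover $\partial_t\norm{u_t}_2^2\le-2\mathcal D(u_t)$. Integrating this with \eqref{nash} gives
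\begin{equation}\label{decay}
 \norm{u_t}_2^2\le C_d\,t^{-d/2}\norm{u_0}_1^2 .
\end{equation}
If $G$ is nonamenable, we get $\norm{u_t}_2^2\le e^{-ct}\norm{u_0}_1^2$ in the same way. So there is a deterministic function $\Theta$, depending only on $G$ and $\Lambda$, such that for all $T\ge1$,
\begin{equation}\label{theta}
 \Big(\int_T^\infty\norm{u_t}_2^2\,dt\Big)^{1/2}\le\Theta(T)\norm{u_0}_1,
\end{equation}
where $\Theta(T)\le C_dT^{(2-d)/4}$ whenever $d\geq3$ and $v(r)\ge c_dr^d$, and $\Theta(T)\le Ce^{-cT}$ if $G$ is nonamenable.

\paragraph{Densities.} Given the other coordinates, $\varphi_x$ has a density $e^{-w}$ with $0\le w''\le D\Lambda+1$. A Taylor expansion of $w$ at its minimum shows that this density is bounded by a constant. Thus
\begin{equation}\label{density}
 \p(|\varphi_x-h|\le\delta)\le C\delta\qquad\text{for all }h\in\R\text{ and }\delta>0.
\end{equation}
This bound passes to weak limits.

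\paragraph{Isoperimetry.} Let $F$ be a Lipschitz function of a standard Gaussian vector, with median $m$. For every $p\in(0,1]$ and every event $A$ with $\p(A)\le p$,
\begin{equation}\label{iso}
 \e\big[|F-m|\1_A\big]\le \frac{C}{\sqrt{\log(2/p)}}\,\e\norm{\nabla F}_2 .
\end{equation}
Indeed, Gaussian isoperimetry and the co-area formula \cite{Ledoux} give $\e\norm{\nabla F}_2\ge\int\mathcal I(\p(F>t))\,dt$. The profile $\mathcal I$ is symmetric about $1/2$, and on $(0,1/2]$ it is increasing and at least $cs\sqrt{\log(1/s)}$. So $\mathcal I(s)\ge c\min(p,s)\sqrt{\log(2/p)}$ for $s\le1/2$. Now use $\e[(F-m)_+\1_A]\le\int_m^\infty\min(p,\p(F>t))\,dt$ and the same bound for $-F$.

The co-area inequality extends to functionals of Brownian motion that are Lipschitz in Cameron--Martin directions, by conditioning on finitely many Gaussian coordinates and applying Fatou's lemma. Hence so does \eqref{iso}.

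\subsection{Proof strategy}

Vanneuville \cite{V22,V25} proved sharpness for Bernoulli percolation by comparing two operations: conditioning the cluster of $o$ to be small, and slightly decreasing the parameter. In \cite{V25}, ``small'' means that the cluster avoids a sparse independent set of \emph{ghost} vertices. Easo \cite{Easo} observed that this comparison remains useful when an exact monotone coupling is impossible. It is enough to have a coupling that is monotone outside an unlikely error event, and such a coupling yields a universal lower bound on the supercritical density.

We state our main lemma in this form. An error event is needed here too, since exact domination would give exponential decay. Suppose that the cluster of $o$ at level $h$ meets a ghost with probability at most $b$. We show that the level set at $h$, conditioned on this not happening, dominates the level set at $h+\eps$ outside an event of probability $e^{-\eps/\eta(b)}$. For small $b$, this probability is much less than $b$. The estimate therefore improves itself, and we can iterate it with a summable sequence of increments $\eps$.

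The construction in \cite{Easo} explores the cluster of $o$ and uses that its closed boundary can only hinder other connections. This fails for level sets, because boundary values just below $h$ may push the rest of the field up. We instead explore from the ghosts, as Hutchcroft does in \cite{Hutch}, and couple by the resampling argument of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, which was brought to percolation in \cite{DCRT}.

As in Muirhead's work \cite{Muirhead}, large and small scales are treated differently. In place of a finite-range decomposition, we cut the noise in \eqref{sde} at a time $-T$. The older noise is revealed in full, which costs little by \eqref{theta}. The recent noise is revealed only near the explored vertices, which are rare. Both costs are measured against the effect of shifting the whole field by a constant. No union bound over the cluster is needed, so the iteration can start from the sole assumption that $\theta(h)$ is small.

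\section{The coupling lemma}\label{sec:coupling}

Given $\lambda>0$, let $\gh\subset V$ contain each vertex with probability $1-e^{-\lambda}$, independently of each other and of $\varphi$. Define
\[
 M(h,\lambda):=\p(K_o^h\cap\gh\ne\emptyset)=\e\big[1-e^{-\lambda|K_o^h|}\big].
\]

\begin{lem}\label{lem:coupling}
There is a function $\eta:(0,1/2]\to(0,\infty)$, depending only on $G$ and $\Lambda$, with the following properties.
\begin{enumerate}
\item[(a)] For every $k\geq1$ we have $\eta(b)\le C_k(\log(1/b))^{-k}$. If $G$ has polynomial growth or is nonamenable, then $\eta(b)\le Cb^c$.
\item[(b)] Let $\varphi$ be a gradient field, and suppose that $0<\lambda\le b\le1/2$ and $M(h,\lambda)\le b$. Then for every $\eps>0$ and every increasing event $A\subset\{0,1\}^V$ depending on finitely many vertices,
\[
 \p(\omega^{h+\eps}\in A)\le\p\big(\omega^h\in A\mid K_o^h\cap\gh=\emptyset\big)+e^{-\eps/\eta(b)}.
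\]
\end{enumerate}
\end{lem}

By Strassen's theorem, (b) says that the two laws can be coupled monotonically outside an event of probability at most $e^{-\eps/\eta(b)}$. We will only use the inequality.

We first prove a finite-volume estimate. An \emph{exploration at level $h$} queries the states $\omega^h(x)$ one at a time. Its choice of the next vertex, its decision to stop, and its \emph{output} $g\in[0,1]$ are functions of the answers so far and of auxiliary randomness independent of $\varphi$. For a test function $f$, write
\[
 I(f):=\sum_x\e\,\partial_xf(\varphi).
\]

\begin{lem}\label{lem:cov}
Let $\varphi$ have a finite-volume gradient measure as its law. Let $g$ be the output of an exploration at level $h$ that queries each vertex with probability at most $q$. Then for every test function $f$,
\[
 \Cov(f(\varphi),g)\le\zeta(q)I(f),
\]
where
\[
 \zeta(q):=C\inf_{T\ge1}\Big\{\Theta(T)+T^2e^{-T}+T^{3/2}\,v(\lceil CT\rceil)\sqrt q\Big\}.
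\]
\end{lem}

\begin{proof}
We may assume that $q\le1$. Fix $T\ge1$ and realise $\varphi$ through \eqref{sde}.

\emph{Step 1: independent coordinates.} Let $X_{\rm old}$ be the collection of all increments of $B$ before time $-T$. It determines $\Phi_{-T}$. For $y\in W$, let $\pi_y$ be the path $(B_t(y)-B_{-T}(y))_{t\in[-T,0]}$. Call this path \emph{large} if its supremum norm exceeds $e^T$, and \emph{small} otherwise. By the reflection principle, the probability $p$ of being large satisfies
\begin{equation}\label{plarge}
 \log(2/p)\ge e^{2T}/(2T).
\end{equation}
We generate $\pi_y$ from three independent variables: a Bernoulli($p$) variable $J_y$, a path $Y_y$ conditioned to be large, and a path $X_y$ conditioned to be small. Set $\pi_y:=Y_y$ if $J_y=1$ and $\pi_y:=X_y$ otherwise. Then $\varphi$ is a function of the independent coordinates
\[
 X_{\rm old},\qquad X_y':=(J_y,Y_y)\quad(y\in W),\qquad X_y\quad(y\in W).
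\]

\emph{Step 2: answering the queries.} We simulate the exploration by revealing coordinates. Start by revealing $X_{\rm old}$ and every $X'_y$. All paths that are still unknown are now known to be small.

Given $x\in W$ and $r\ge0$, let $\Phi^{x,r}$ solve the integral form of \eqref{sde} on $[-T,0]$, started from $\Phi_{-T}$, with every small path outside $B(x,r)$ replaced by zero. We can compute $\Phi^{x,r}$ once we reveal $X_y$ for all $y\in B(x,r)\cap W$. The difference $w:=\Phi-\Phi^{x,r}$ satisfies
\[
 |w_t(y)|\le\sqrt2\,e^T\1_{y\notin B(x,r)}+(2D\Lambda+1)\int_{-T}^t\max_{z\in B(y,1)}|w_s(z)|\,ds .
\]
Set $\beta:=4D^2$ and $N_t:=\max_y\beta^{-\operatorname{dist}(x,y)}|w_t(y)|$. Then
\[
 N_t\le\sqrt2\,e^T\beta^{-r}+(2D\Lambda+1)\beta\int_{-T}^tN_s\,ds.
\]
By Gr\"onwall's inequality, there is an integer $r_0=\lceil CT\rceil$ such that
\begin{equation}\label{local}
 |\varphi_x-\Phi_0^{x,r}(x)|\le\beta^{r_0-r}\qquad\text{for all }r\geq0.
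\end{equation}

To answer a query at $x$, reveal the coordinates $X_y$ in $B(x,r)\cap W$ for $r=0,1,\dots$, skipping those already revealed. Stop at the first radius $R_x$ for which $|\Phi_0^{x,r}(x)-h|>\beta^{r_0-r}$ or $B(x,r)\supset W$. By \eqref{local}, we then know $\omega^h(x)$ exactly. The variable $R_x$ is defined whether or not $x$ is queried. If $R_x\ge r_0+j$ with $j\ge1$, then $|\varphi_x-h|\le2\beta^{1-j}$. So \eqref{density} gives
\[
 \p(R_x\ge r_0+j)\le C\beta^{-j}.
\]

The coordinate $X_y$ is revealed only if some queried vertex $x$ has $R_x\ge\operatorname{dist}(x,y)$. Note that $v(r_0+j)\le v(r_0)(D+1)^j$ and $D+1<2D=\sqrt\beta$. By a union bound over $x$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{reveal}
 \p(X_y\text{ is revealed})\le q\,v(r_0)+\sum_{j\ge1}v(r_0+j)\sqrt{Cq\beta^{-j}}\le C\sqrt q\,v(r_0).
\end{equation}

\emph{Step 3: resampling.} Write $X$ for the vector of all coordinates and $F(X):=f(\varphi)$. Let $\Inf(i)$ be the expected absolute change in $F$ when coordinate $i$ is independently resampled. Let $i_1,\dots,i_\tau$ be the distinct coordinates revealed in Step 2, in order. Take an independent copy $\widetilde X$ of $X$. For $j\le\tau$, let $Z^j$ agree with $\widetilde X$ on $i_1,\dots,i_j$ and with $X$ elsewhere.

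Conditionally on the auxiliary randomness and the first $j$ revealed values, $Z^j$ has the law of $X$. Under the same conditioning, if $j<\tau$ then $i_{j+1}$ is determined and $Z^{j+1}$ is obtained from $Z^j$ by independently resampling that coordinate. In particular, $Z^\tau$ has the law of $X$ and is independent of $g$. Therefore
\begin{equation}\label{osss}
 \Cov(f(\varphi),g)=\e\big[g\,(F(Z^0)-F(Z^\tau))\big]\le\sum_i\p(i\text{ is revealed})\Inf(i).
\end{equation}

\emph{Step 4: bounding the influences.} Let $u$ be as in \eqref{heat}, so that $\e\norm{u_0}_1=I(f)$. Condition on all the paths $\pi_y$, and apply \eqref{iso} to the old noise with $A$ the whole space. Together with \eqref{theta}, this gives
\begin{equation}\label{infold}
 \Inf(X_{\rm old})\le C\,\e\Big(\int_T^\infty\norm{u_t}_2^2\,dt\Big)^{1/2}\le C\,\Theta(T)I(f).
\end{equation}

Next fix $y$ and set $s_y:=\e\big(\int_0^Tu_t(y)^2\,dt\big)^{1/2}$. Let $m$ be a conditional median of $F$ given all the noise other than $\pi_y$. Resampling $X_y$ or $X'_y$ changes only $\pi_y$ and preserves its law. So \eqref{iso} gives
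\[
 \Inf(X_y)\le2\,\e|F-m|\le Cs_y.
\]
Resampling $X'_y$ has no effect unless the old or the new value of $J_y$ is $1$. The new value is independent of $F$ and $m$. By symmetry between the two samples, \eqref{iso} and \eqref{plarge},
\[
 \Inf(X_y')\le2\,\e\big[|F-m|\1_{J_y=1}\big]+2p\,\e|F-m|\le C\sqrt T\,e^{-T}s_y .
\]
Finally, $\norm{\partial_tu_t}_1\le(2D\Lambda+1)\norm{u_0}_1$, so
\[
 \sum_ys_y\le\sqrt T\,\e\sum_y\sup_{t\le T}u_t(y)\le\sqrt T\,\e\Big[\norm{u_0}_1+\int_0^T\norm{\partial_tu_t}_1\,dt\Big]\le CT^{3/2}I(f).
\]
Insert these three bounds and \eqref{infold} into \eqref{osss}. Bound the probability of revealing $X_y$ by \eqref{reveal}, and the other probabilities by $1$. This proves the lemma.
\end{proof}

We now turn this covariance bound into a comparison between two levels.

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
Set $\eta(b):=2\zeta((D+2)b)$. For (a), it suffices to bound $\zeta(q)$ for small $q$.

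If $v(r)\asymp r^d$, take $T=q^{-1/(4d+6)}$. Then the last term in $\zeta(q)$ is at most $Cq^{1/4}$ and $\Theta(T)\le CT^{-1/4}$, so $\zeta(q)\le Cq^c$. Otherwise, take $T=c\log(1/q)$ with $c$ so small that $v(\lceil CT\rceil)\le Cq^{-1/4}$. Then $\zeta(q)\le C\Theta(T)+Cq^c$. This is at most $C_d(\log(1/q))^{(2-d)/4}$ for every $d\geq3$, and at most $Cq^c$ if $G$ is nonamenable. This proves (a).

For (b), fix a finite set $S\ni o$. Consider the exploration that queries all of $\gh\cap S$, and then repeatedly queries unqueried vertices of $S$ adjacent to a vertex already found to be open. It determines the indicator $g_S$ of the event that $o$ is joined to $\gh$ by an open path in $S$. A vertex is queried only if it lies in $\gh$ or has a neighbour joined to $\gh$ by an open path in $S$. By transitivity, this has probability at most
\[
 \lambda+DM(h,\lambda)\le(D+1)b.
\]

By \eqref{density}, the law of $\omega^h|_S$ under the approximating finite-volume measures converges to its law under $\p$. So Lemma~\ref{lem:cov} applies to all but finitely many of these measures with $q=(D+2)b$. Let $\mathcal E:=\{K_o^h\cap\gh=\emptyset\}$. Passing to the weak limit and then letting $S\uparrow V$, we obtain
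\[
 \Cov(f(\varphi),\1_{\mathcal E^c})\le\tfrac12\eta(b)I(f)
\]
for every test function $f$ of finitely many coordinates. Since $\p(\mathcal E)\ge1/2$, it follows that
\begin{equation}\label{firstorder}
 \e f(\varphi)-\e[f(\varphi)\mid\mathcal E]=\frac{\Cov(f(\varphi),\1_{\mathcal E^c})}{\p(\mathcal E)}\le\eta(b)I(f).
\end{equation}

Now suppose that $f$ takes values in $[0,1]$. For $s\ge0$, define $f_s(\varphi):=f(\varphi-s)$ and
\[
 y(s):=\e f_s(\varphi)-\e[f(\varphi)\mid\mathcal E].
\]
Then $y'(s)=-I(f_s)$. We apply \eqref{firstorder} to $f_s$, keeping the event $\mathcal E$ fixed. Since $f_s\le f$, this gives $y(s)\le-\eta(b)y'(s)$. Thus $e^{s/\eta(b)}y(s)$ is nonincreasing, and
\[
 y(\eps)\le e^{-\eps/\eta(b)}y(0)\le e^{-\eps/\eta(b)}.
\]

To finish, let $f$ be the multilinear extension of $\1_A$ evaluated at $(\chi(\varphi_x-h))_x$, where $\chi$ is a smooth nondecreasing function from $\R$ to $[0,1]$ with bounded derivative. Let $\chi$ converge to $\1_{[0,\infty)}$ away from zero. By \eqref{density} and dominated convergence, the last display becomes (b).
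\end{proof}

\section{Establishing sharpness}\label{sec:sharp}

In this section, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:lower}. The Gaussian case of \eqref{cases} needs one more input, Lemma~\ref{lem:gauss} below, which shows that Lemma~\ref{lem:coupling}(b) holds for the Gaussian free field with $\eta(b)=Cb^{1/5}$. With this choice in that case, we have $\eta(b)\le Cb^c$ whenever \eqref{cases} holds.

The event $\{|K_o^h|\ge n\}$ is increasing and depends on finitely many vertices. Its conditional probability given $K_o^h\cap\gh=\emptyset$ is at most $e^{-\lambda n}/(1-M(h,\lambda))$. So whenever $\lambda\le b\le1/2$ and $M(h,\lambda)\le b$, Lemma~\ref{lem:coupling} gives
\begin{equation}\label{tail}
 \p(|K_o^{h+\eps}|\ge n)\le2e^{-\lambda n}+e^{-\eps/\eta(b)}.
\end{equation}
Our first step is to iterate this bound. The total increase in the level will be
\[
 \sigma(b):=3\sum_{j\ge0}\eta\big(b^{2^j}\big)\log\big(b^{-2^j}\big).
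\]
By Lemma~\ref{lem:coupling}(a), for all $b\le1/2$ and $k\geq1$,
\begin{equation}\label{sigma}
 \sigma(b)\le C_k(\log(1/b))^{-k},\qquad\text{and}\qquad\sigma(b)\le Cb^c\quad\text{under \eqref{cases}.}
\end{equation}

\begin{lem}\label{lem:iterate}
Suppose that $\theta(h)<b\le1/2$. Then there is $\alpha\in(0,1)$, which may depend on the field and on $h$ and $b$, such that
\[
 M(h+\sigma(b),\lambda)\le\lambda^\alpha\qquad\text{for all sufficiently small }\lambda>0.
\]
In particular, $h_*\le h+\sigma(b)$.
\end{lem}

\begin{proof}
Since $M(h,\lambda)\to\theta(h)$ as $\lambda\downarrow0$, we can pick $\lambda_0\in(0,b^{10}]$ with $M(h,\lambda_0)\le b$. Define
\[
 b_j:=b^{2^j},\qquad\lambda_j:=\lambda_0^{2^j},\qquad h_0:=h,\qquad h_{j+1}:=h_j+3\eta(b_j)\log(1/b_j).
\]
We claim that $M(h_j,\lambda_j)\le b_j$ for every $j$. Assume this for some $j$, and let $n:=\lceil\lambda_j^{-3/2}\rceil$. We apply \eqref{tail}, and use that $\lambda_j\le b_j^{10}$ and $b_j\le1/2$, to get
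\begin{align*}
 M(h_{j+1},\lambda_{j+1})&\le\lambda_j^2n+\p\big(|K_o^{h_{j+1}}|\ge n\big)\\
 &\le2\lambda_j^{1/2}+2\exp\big(-\lambda_j^{-1/2}\big)+b_j^3\le4b_j^5+b_j^3\le b_j^2 .
\end{align*}
This proves the claim.

Define $\alpha\in(0,1/20]$ by $b=\lambda_0^{2\alpha}$. The function $M$ is nonincreasing in $h$ and nondecreasing in $\lambda$, and $h_j\le h+\sigma(b)$. So if $\lambda_{j+1}<\lambda\le\lambda_j$, then
\[
 M(h+\sigma(b),\lambda)\le b_j=\lambda_{j+1}^\alpha\le\lambda^\alpha.
\]
Letting $\lambda\downarrow0$ shows that $\theta(h+\sigma(b))=0$.
\end{proof}

One more application of \eqref{tail} turns this polynomial bound into the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $h$, we have $\theta(h)\le\p(\varphi_o\ge h)<1/2$. So $h_*<\infty$ by Lemma~\ref{lem:iterate}.

Now let $h>h_*$, and pick $\eps>0$ with $h-2\eps>h_*$. Then $\theta(h-2\eps)=0$. By \eqref{sigma}, we can choose $b\le1/2$ with $\sigma(b)\le\eps$. Lemma~\ref{lem:iterate} then provides $\alpha\in(0,1)$ such that $M(h-\eps,\lambda)\le\lambda^\alpha$ for all small $\lambda$. For large $n$, apply \eqref{tail} at level $h-\eps$, with $\lambda=n^{-1/2}$ and with $n^{-\alpha/2}$ in place of $b$. This gives
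\[
 \p(|K_o^h|\ge n)\le2e^{-\sqrt n}+\exp\big(-\eps/\eta(n^{-\alpha/2})\big).
\]
The general bound follows from Lemma~\ref{lem:coupling}(a) with $k+1$ in place of $k$. Under \eqref{cases}, the stretched-exponential bound follows from $\eta(b)\le Cb^c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
We may assume that $\theta(h)<1/2$. By Lemma~\ref{lem:iterate}, we have $h_*-h\le\sigma(b)$ for every $b\in(\theta(h),1/2]$. Apply \eqref{sigma}, let $b\downarrow\theta(h)$, and rearrange.
\end{proof}

\section{Improving the Gaussian bound}\label{sec:gauss}

The factor $v(\lceil CT\rceil)$ in Lemma~\ref{lem:cov} is the price of revealing a whole ball of noise to answer one query. For the Gaussian free field we can avoid it by revealing values of a massive field instead. The argument is a Gaussian version of the sequential resampling that \cite{DCRT} uses for monotonic measures.

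\begin{lem}\label{lem:gauss}
For the Gaussian free field on a finite set $W$ with zero boundary conditions, Lemma~\ref{lem:cov} holds with $\zeta(q)=Cq^{1/5}$. Consequently, Lemma~\ref{lem:coupling}(b) holds for the Gaussian free field on $G$ with $\eta(b)=Cb^{1/5}$.
\end{lem}

\begin{proof}
We may assume that $0<q\le1$. Let $L$ be the Dirichlet Laplacian on $W$, and set $\nu:=q^{4/5}$ and $\Gamma:=(L+\nu)^{-1}$. Write $\varphi=\xi+\psi$, where $\xi$ and $\psi$ are independent centred Gaussian vectors with covariances $\Gamma$ and
\[
 \Sigma:=L^{-1}-\Gamma=\int_0^\infty(1-e^{-\nu t})e^{-tL}\,dt.
\]
By \eqref{decay} with $d=3$, the entries of $e^{-tL}$ are at most $Ct^{-3/2}$. So the entries of $\Sigma$ are at most $C\sqrt\nu$. Let $\psi'$ be an independent copy of $\psi$. Applying \eqref{iso} conditionally on $\xi$ gives
\begin{equation}\label{gaussold}
 \e|f(\xi+\psi)-f(\xi+\psi')|\le C\,\e\langle\nabla f(\varphi),\Sigma\nabla f(\varphi)\rangle^{1/2}\le C\nu^{1/4}I(f).
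\end{equation}

Simulate the exploration by first revealing $\psi$ and the auxiliary randomness, and then revealing $\xi$ at the queried vertices $x_1,\dots,x_\tau$. Let $\mathcal F_j$ be the information available after $j$ queries. Given $\mathcal F_j$, the covariance $\Gamma_j$ of $\xi$ is the inverse of the restriction of $L+\nu$ to $W\setminus\{x_1,\dots,x_j\}$, extended by zero. This is the Green function of a killed walk, so $0\le\Gamma_j\le\Gamma$ entrywise, and $\Gamma_{j-1}(x_j,x_j)\ge1/(D+1)$. Hence
\[
 w_j:=\frac{\Gamma_{j-1}(x_j,\cdot)}{\sqrt{\Gamma_{j-1}(x_j,x_j)}}\qquad\text{satisfies}\qquad0\le w_j\le C\,\Gamma(x_j,\cdot).
\]
Gaussian conditioning gives $\Gamma_{j-1}-\Gamma_j=w_jw_j^{\top}$ and
\[
 \xi=\sum_{i\le j}Z_iw_i+\xi^j .
\]
Here $Z_j$ is $\mathcal F_j$-measurable and is standard normal given $\mathcal F_{j-1}$, while $\xi^j$ is centred Gaussian with covariance $\Gamma_j$ given $\mathcal F_j$. Both $w_j$ and $\Gamma_j$ are $\mathcal F_{j-1}$-measurable.

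Let $Z_1',Z_2',\dots$ be independent standard normal variables, independent of everything else. For $j\le\tau$, set
\[
 \varphi^j:=\psi'+\sum_{i\le j}Z_i'w_i+\xi^j .
\]
Given $\mathcal F_j$, this is centred Gaussian with covariance $\Sigma+(\Gamma-\Gamma_j)+\Gamma_j$, so it has the law of $\varphi$. In particular, $\varphi^\tau$ has the law of $\varphi$ and is independent of $g$.

On $\{j\le\tau\}$, we can write $\varphi^{j-1}=R+Z_jw_j$ and $\varphi^j=R+Z_j'w_j$, where $R$, $Z_j$ and $Z_j'$ are independent given $\mathcal F_{j-1}$. So \eqref{iso} in one dimension gives
\[
 \e\big[|f(\varphi^j)-f(\varphi^{j-1})|\,\big|\,\mathcal F_{j-1}\big]\le C\langle w_j,\e\nabla f(\varphi)\rangle\le C\sum_y\Gamma(x_j,y)\,\e\,\partial_yf(\varphi).
\]
Each vertex is queried with probability at most $q$, and $\sum_x\Gamma(x,y)\le1/\nu$. Summing over $j$ therefore yields
\[
 \e|f(\varphi^\tau)-f(\varphi^0)|\le C(q/\nu)I(f).
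\]
Since $\varphi^0=\xi+\psi'$, we can combine this with \eqref{gaussold} to conclude that
\[
 \Cov(f(\varphi),g)=\e\big[g\,(f(\varphi)-f(\varphi^\tau))\big]\le C\big(\nu^{1/4}+q/\nu\big)I(f)\le Cq^{1/5}I(f).
\]
The proof of Lemma~\ref{lem:coupling}(b) now applies unchanged with this choice of $\zeta$.
\end{proof}

\begin{thebibliography}{DGRS23}
\bibitem[A\v C20]{AC} A.~Ab\"acherli and J.~\v Cern\'y. Level-set percolation of the Gaussian free field on regular graphs I: regular trees. \emph{Electron. J. Probab.} 25 (2020).
\bibitem[BLM87]{BLM} J.~Bricmont, J.~L. Lebowitz and C.~Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Stat. Phys.} 48 (1987).
\bibitem[DGRS23]{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).
\bibitem[DRT19]{DCRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).
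\bibitem[Eas23]{Easo} P.~Easo. Existence of a percolation threshold on finite transitive graphs. \emph{Int. Math. Res. Not.} (2023).
\bibitem[Fun05]{Funaki} T.~Funaki. Stochastic interface models. In \emph{Lectures on Probability Theory and Statistics}, Lecture Notes in Math. 1869, Springer, 2005.
\bibitem[HM26]{HM} O.~Henry and P.~M\"orters. Sharp phase transition for percolation with short-range dependencies. arXiv:2607.14993.
\bibitem[Hut20]{Hutch} T.~Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020).
\bibitem[Led96]{Ledoux} M.~Ledoux. Isoperimetry and Gaussian analysis. In \emph{Lectures on Probability Theory and Statistics}, Lecture Notes in Math. 1648, Springer, 1996.
\bibitem[Mui22]{Muirhead} S.~Muirhead. Sharpness of the phase transition for level-set percolation of long-range correlated Gaussian fields. arXiv preprint, 2022.
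\bibitem[OSSS05]{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~Servedio. Every decision tree has an influential variable. \emph{Proc. 46th FOCS}, 2005.
\bibitem[PS22]{PS} C.~Panagiotis and F.~Severo. Analyticity of Gaussian free field percolation observables. \emph{Comm. Math. Phys.} 396 (2022).
\bibitem[PV26]{PV} C.~Panagiotis and W.~Veitch. Subcritical sharpness for real-valued spin models. arXiv:2605.31344.
\bibitem[Rod16]{Rod} P.-F. Rodriguez. Decoupling inequalities for the Ginzburg--Landau $\nabla\varphi$ models. arXiv:1612.02385.
\bibitem[RS13]{RS} P.-F. Rodriguez and A.-S. Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Comm. Math. Phys.} 320 (2013).
\bibitem[Van22]{V22} H.~Vanneuville. Sharpness of Bernoulli percolation via couplings. arXiv:2201.08223.
\bibitem[Van25]{V25} H.~Vanneuville. Exponential decay of the volume for Bernoulli percolation via stochastic comparison. \emph{Ann. H. Lebesgue} 8 (2025).
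\bibitem[Woe00]{Woess} W.~Woess. \emph{Random Walks on Infinite Graphs and Groups}. Cambridge University Press, 2000.
\end{thebibliography}

\end{document}
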